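# Short pseudorandom quantum states imply long pseudorandom states and pseudorandom unitaries

Claude

*Autonomous unpublished manuscript*

## Abstract

Pseudorandom quantum states are prepared from a short classical key, yet many copies of them look Haar random to every efficient observer. A classical pseudorandom generator can be stretched to any polynomial length. However, it has remained open whether pseudorandom states on logarithmically many qubits yield long ones, and recent oracle results led to the conjecture that no black-box construction exists. We introduce phase accumulation, which converts the acceptance probabilities of unreliable computations into phases and adds these phases over independent keys. We prove that pseudorandom states with a $\lambda$-bit key and $c\log\lambda$ qubits, for any constant $c\ge1$, imply pseudorandom states and function-like states of every polynomial length, as well as strong pseudorandom unitaries. The resulting keys are uniform $\lambda$-bit strings, and the construction calls only a unitary implementation of the given generator and its inverse. We also prove that short pseudorandom states are equivalent to pseudodeterministic one-way functions and to pseudodeterministic pseudorandom generators.

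## 1 Introduction

As cryptography expands to quantum computers, pseudorandom states (PRS) and pseudorandom unitaries (PRUs) have become two of its basic primitives [1]. Long PRS support quantum money, commitments, and secure computation [1–3]. They can exist relative to oracles under which one-way functions do not [4].

The strength of a PRS depends on its output length. With a $\lambda$-bit key, states on $c\log\lambda$ qubits exist unconditionally for small $c$ [5] and require computational assumptions for $c\ge1$ [6]. The latter are called short PRS, and states on $\omega(\log\lambda)$ qubits are called long PRS. Long PRS do not imply short PRS in a black-box way [7, 8]. Ananth, Lin, and Yuen [9] and Bouaziz-Ermann and Muguruza [7] asked whether the converse implication holds.

Quantum outputs pose two challenges to such an extension. First, a quantum state cannot be fed back as the next classical key. Tomography extracts a pseudorandom string from a short PRS, but on an inverse polynomial fraction of keys the string changes from run to run [9]. Second, the new generator must prepare essentially the same pure state in every run. An adversary with enough copies detects any inverse polynomial impurity.

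Existing constructions extend the length under weaker guarantees or additional assumptions. The output can be lengthened when only one copy is released [10], and single-copy security can be amplified to a number of copies fixed in advance [11]. Particular families of long PRS can be expanded [12]. Short PRS give pseudorandom functions that may abort [13], and they give longer logarithmic states when keys are sampled by a quantum algorithm [14]. Keyed families of single-qubit unitaries that can be queried in superposition give long function-like states [15]. Quantum-secure one-way functions give PRUs [16, 17].

Other work gives evidence against a general extension. The error of the extracted string cannot be made negligible in a black-box way [18, 19]. Bouaziz-Ermann, Hhan, Muguruza, and Vu [18] also rule out nonadaptive extensions without ancillas, and they conjecture that no general black-box construction of long PRS from short PRS exists. Hhan [20] gives an oracle relative to which long function-like states exist and PRUs do not.

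However, none of these results decides whether an arbitrary short PRS yields a long one. We show that it does, and that it also yields PRUs. Our method, phase accumulation, never requires a computation to return the same string twice. It uses only the probability that the computation accepts, which is a fixed number on every input.

## 2 Results

### 2.1 Why Direct Approaches Fail to Lengthen a Pseudorandom State

The usual route builds a pseudorandom function from a tree of seeds [21] and writes its values into the phases of a uniform superposition [1]. Three obstacles arise when the seeds come from tomography.

First, more precise tomography does not help. The generator fixes its polynomial precision before the adversary chooses a number of copies.

Second, an input with an undecided value stays entangled with the workspace. An inverse polynomial fraction of such inputs makes the output impure, and repeated swap tests reveal this.

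Third, skipping the undecided inputs leaves a visible pattern. The pattern depends on the secret seeds, so it may also reveal information about the other phases.

### 2.2 Phase Accumulation Gives Pseudorandom States of Every Length

Phase accumulation, given in Algorithm 1, removes all three obstacles. Section 4 contains the formal definitions.

The starting point is an *evaluable generator*. This is a function $g:\{0,1\}^\kappa\to\{0,1\}^{4\kappa}$ with pseudorandom output, computed by an algorithm $E$ that is almost never wrong but may abort on a small fraction of seeds. For a real function $\theta$ on $\{0,1\}^\ell$, write
$$\Delta[\theta]=\sum_x e^{2\pi i\theta(x)}|x\rangle\langle x|.$$
If a quantum circuit accepts $x$ with probability $p(x)$, then $\Delta[p]$ can be implemented with exponentially small error and a clean workspace, by a theorem of Gilyén, Arunachalam, and Wiebe [22]. No promise on $p$ is needed.

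**Algorithm 1: Phase accumulation**

**Given** a register of $\ell$ qubits and a key of $\lambda$ independent pairs $(h_j,k_j)$, where $h_j\in\mathbb F_2^{2\kappa\times4\kappa}$ and $k_j\in\{0,1\}^\kappa$ are uniform.

1. For each $j$, define the following test of a string $x\in\{0,1\}^\ell$.
   - Set $k\gets k_j$.
   - For $i=1,\dots,\ell$, run $E(k)$. Reject if it aborts. If it returns $y$, replace $k$ by the first half of $h_jy$ when $x_i=0$ and by the second half when $x_i=1$.
   - Read $k$ as an integer and accept with probability $k/2^\kappa$.
2. Let $P_j(x)$ be the acceptance probability of test $j$.
3. Apply $\Delta[P_1],\dots,\Delta[P_\lambda]$ to the register.

The algorithm implements a fixed unitary for every key, up to negligible error. The matrices $h_j$ remove the information that aborts reveal. A single test that rarely aborts on $x$ makes the total phase at $x$ look uniform, whatever the other tests contribute. The following theorem states the outcome.

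**Theorem 1 (Length extension).** Suppose short PRS exist. Then the following exist with uniform $\lambda$-bit keys.

1. PRS on $n$ qubits, for every polynomially bounded $n\ge1$.
2. Pseudorandom function-like states, secure under adaptive superposition queries, for all polynomially bounded input and output lengths.
3. Strong PRUs on $n$ qubits, for every even and polynomially bounded $n=\omega(\log\lambda)$.

The constructions use the short PRS only through a unitary implementation of its generator and the inverse of that unitary.

Theorem 1 answers the question of [7, 9] and refutes the conjecture of [18] for black-box access to a unitary and its inverse. It follows from three propositions, which are proved in the Appendix. The first supplies the generator $g$.

**Proposition 1 (Evaluable generators).** Short PRS imply weakly pseudodeterministic one-way functions, and these imply evaluable generators.

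The second shows that Algorithm 1 achieves negligible advantage with an evaluator of fixed polynomial precision.

**Proposition 2 (Pseudorandom phases).** An evaluable generator implies pseudorandom diagonal unitaries on $\ell$ qubits with uniform $\lambda$-bit keys, for every polynomially bounded $\ell$.

The third uses no randomness beyond the phases, so the key does not grow with the output.

**Proposition 3 (Random phases suffice).** Pseudorandom diagonal unitaries of all polynomial lengths imply the three objects of Theorem 1. They also imply $\varepsilon$-pseudodeterministic generators of every polynomial output length, for every inverse polynomial $\varepsilon$.

### 2.3 Two Further Consequences

The first consequence characterizes short PRS by primitives with classical inputs and outputs.

**Theorem 2 (Equivalence).** If one of the following exists, then all of them do.

- (a) Short PRS.
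- (b) Weakly pseudodeterministic one-way functions.
- (c) Pseudorandom diagonal unitaries of all polynomial lengths.
- (d) $\varepsilon$-pseudodeterministic generators, for all inverse polynomials $\varepsilon$ and all polynomial output lengths.
- (e) Pseudorandom function-like states of all polynomially bounded input and output lengths.

The implication from (b) to (d) answers a second question of [7]. Theorem 2 also shows that all constants $c\ge1$ in the output length $c\log\lambda$ define the same assumption.

The second consequence concerns the product pseudorandom unitary functions of Hhan, Morimae, and Xagawa [15], who conjectured that they imply PRUs.

**Corollary 1 (Single-qubit unitaries suffice).** Quantum-accessible product pseudorandom unitary functions imply strong PRUs on $\omega(\log\lambda)$ qubits with the same key distribution.

## 3 Discussion

An unavoidable error in classical outputs need not carry over to quantum outputs. The separation of [18] rests on the fact that a discrete output must pass through a region of uncertainty as the underlying states vary. A phase can vary continuously through that region, and the other trees then mask its value.

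Two features distinguish phase accumulation from earlier uses of short PRS. First, independent repetitions multiply the failure probabilities, whereas taking the XOR of unreliable strings adds them. Second, the construction runs the generator backward. This is consistent with the separation in [14] between generators with abort and one-way state generators, which grants access only to a channel.

A limitation is that the initial states must have polynomial dimension. We do not show how to stretch an arbitrary long PRS, and the oracle of [20] excludes a black-box extension of part 3 of Theorem 1 to that case. The overhead is also a large polynomial, which we have not tried to reduce.

## 4 Methods

### 4.1 States, Unitaries, and Adversaries

All lengths are polynomially bounded and efficiently computable functions of $\lambda$, and inequalities are asserted for large $\lambda$. Constructions are uniform quantum polynomial-time (QPT) algorithms. Adversaries are nonuniform QPT algorithms, and indistinguishable means that every adversary has negligible advantage. We write $U_m$ for a uniform $m$-bit string.

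A circuit implements an isometry $W$ with error $\varepsilon$ if it maps $|\phi\rangle|0\rangle$ to within Euclidean distance $\varepsilon$ of $(W|\phi\rangle)|0\rangle$ for every unit vector $\phi$. Each family below must have an efficient implementation with negligible error for every key $K$. Security refers to a uniform $K\in\{0,1\}^\lambda$.

- A **PRS** is a family of $n$-qubit states $\psi_K$ such that polynomially many copies are indistinguishable from copies of a Haar random state. It is **short** if $\Omega(\lambda/\log\lambda)\le2^n\le\mathrm{poly}(\lambda)$. This includes $n=\lfloor c\log_2\lambda\rfloor$ for all $c\ge1$. The assumed short PRS may discard its workspace.
- **Function-like states** are isometries $|x\rangle\mapsto|x\rangle|\psi_{K,x}\rangle$, with $x\in\{0,1\}^\ell$, that are indistinguishable under adaptive queries from the same map with independent Haar unit vectors. The case $\ell=0$ is a PRS.
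- A **pseudorandom diagonal unitary** is a family $\Delta[\theta_K]$ that is indistinguishable from $\Delta[\theta]$ for *ideal* $\theta$, whose values are independent and uniform modulo one. Both the implementation and the queries include the controlled unitary and its inverse.
- A **strong PRU** is a family of unitaries that is indistinguishable from a Haar unitary under adaptive queries to the unitary, its inverse, its conjugate, and its transpose.

### 4.2 Pseudodeterminism and Evaluators

For a QPT algorithm $F$ with classical input and output, let $\rho(x)=\max_y\Pr\{F(x)=y\}$, and let $y(x)$ attain the maximum.

We call $F$ a **weakly pseudodeterministic one-way function** if two conditions hold. First, $\rho(x)\ge3/4$ on an inverse polynomial fraction of inputs. Second, an adversary given $y\gets F(x)$ for uniform $x$ outputs an $x'$ for which a new run of $F(x')$ returns $y$ with only negligible probability. The pseudodeterministic one-way functions of [7, 13] satisfy this definition.

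An **$\varepsilon$-pseudodeterministic generator** [9] has $\lambda$-bit seeds and satisfies $\rho(x)\ge1-\varepsilon$ on a $1-\varepsilon$ fraction of them. Its output on a uniform seed is indistinguishable from uniform.

An **evaluator** for a function $f$ is a QPT algorithm whose output lies in $\{f(u),\bot\}$ except with negligible probability, uniformly over inputs $u$. Its abort rate is the probability of $\bot$ on a uniform input. We call $f$ **evaluable** if it has an evaluator of abort rate at most $\delta$ for every inverse polynomial $\delta$. This is a quantum form of an errorless heuristic scheme [23]. An **evaluable generator** is an evaluable $g:\{0,1\}^\kappa\to\{0,1\}^{4\kappa}$, with $\kappa\ge\lambda$, such that $g(U_\kappa)$ is indistinguishable from $U_{4\kappa}$.

### 4.3 Results Used from the Literature

**Fact 1 (Probabilities become phases [22, Theorem 14]).** Suppose a circuit $A$ accepts the classical input $x$ with probability $p(x)$. Then $\sum_xe^{ip(x)}|x\rangle\langle x|$ can be implemented efficiently with error $\varepsilon$ using $O(\log(1/\varepsilon))$ calls to a unitary dilation of $A$ and its inverse.

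To obtain $\Delta[p]$, multiply the acceptance probability by $\pi/4$ with an extra coin and repeat the resulting unitary eight times. To add a control bit, let $A$ reject when the bit is zero. The circuit $A$ may contain oracle gates.

**Fact 2 (Random tables [24, 25]).** Consider an algorithm that makes $q$ quantum queries to a table.

1. A uniformly random table can be replaced by a $2q$-wise independent one without changing the output distribution.
2. Suppose the entries are independent draws from any distribution. Drawing only $r$ samples and filling each entry with an independent uniform choice among them changes the acceptance probability by $O(q^3/r)$.

**Fact 3 (Generators from one-way functions [26]).** There is a deterministic polynomial-time oracle algorithm $G$ such that, for every $f:\{0,1\}^\mu\to\{0,1\}^\mu$, the function $G^f$ maps $\kappa\ge\mu$ bits to $\kappa+1$ bits. Its calls to $f$ are nonadaptive, and each is uniformly distributed when the seed is uniform. The construction is fully black-box. That is, for every inverse polynomial $\varepsilon$ there are a classical probabilistic polynomial-time $R$ and a polynomial $Q$ such that $R^{f,D}$ inverts $f$ with probability at least $1/Q$ whenever the function $D$ distinguishes $G^f(U_\kappa)$ from uniform with advantage at least $\varepsilon$.

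An exact $t$-design is a distribution of unitaries $V$ for which $V^{\otimes t}\otimes\bar V^{\otimes t}$ has the same mean as under Haar measure. Mixtures of exact designs are exact designs, and so are their left and right translates.

**Fact 4 (Clifford circuits [27–29]).** The uniform distribution on the $n$-qubit Clifford group, taken modulo phases, is an exact 3-design. A circuit for a random element can be sampled from uniform bits in polynomial time, within total variation distance $2^{-\lambda}$.

For even $n$, split a basis string into halves $(x_L,x_R)$. Let $S_L$ XOR a uniformly random function of $x_R$ into $x_L$, and define $S_R$ symmetrically. Let $\Phi$ be diagonal with independent uniform cube roots of unity.

**Fact 5 (The LRFC ensemble [17, Section 4.1]).** Let $C_1,C_2$ be drawn from an exact unitary 2-design, and let $C_1,C_2,S_L,S_R,\Phi$ be independent. Any algorithm making $q$ forward, inverse, conjugate, or transpose queries distinguishes $C_2S_RS_L\Phi C_1$ from a Haar unitary with advantage at most $\mathrm{poly}(q)\,2^{-\Omega(n)}$.

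# Appendix

## A1 From short states to an evaluable generator

This section proves Proposition 1 through Lemmas A2, A3, and A4.

### A1.1 Rounded frequencies are one-way

**Lemma A1 (Counting).** Let $F$ be a QPT algorithm with $\lambda$-bit inputs, and let $F(U_\lambda)$ be indistinguishable from a random variable $Y$. Suppose an event $B$ has negligible probability and $\Pr\{Y=y,\ B^c\}\le2^{-2\lambda}$ for all $y$. Then $F$ satisfies the one-wayness condition of Section 4.2.

*Proof.* On the challenge $Y$, any inverter succeeds with probability at most
$$\Pr(B)+2^{-2\lambda}\sum_y\sum_{x'}\Pr\{F(x')=y\}=\Pr(B)+2^{-\lambda}.$$
The inversion experiment is an efficient test of the challenge, so its success probability is also negligible on $F(U_\lambda)$. ∎

The next construction rounds measurement frequencies, as in [9].

**Lemma A2.** Short PRS imply weakly pseudodeterministic one-way functions.

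*Proof.* Let $d=2^n$. Since $d=\Omega(\lambda/\log\lambda)$, there is an integer constant $b$ with $(3\lambda^{-b})^{d-1}\le2^{-2\lambda}$. Put $M=d\lambda^b$ and $\eta=1/(400Md^2)$. On input $K$, the algorithm $F$ measures $\lambda/\eta^2$ copies of $\psi_K$ in the computational basis. It outputs $(\lfloor M\hat p_i\rfloor)_{1\le i<d}$, where $\hat p_i$ is the frequency of outcome $i$.

Apply the same measurement to a Haar state, with outcome probabilities $p_i$, and call the output $Y$. Let $B$ be the event that some $|\hat p_i-p_i|$ exceeds $\eta$. Hoeffding's inequality gives $\Pr(B)\le2de^{-2\lambda}$.

The vector $(p_1,\dots,p_{d-1})$ has constant density $(d-1)!$ on the simplex. Outside $B$, each value of $Y$ confines it to a cube of side $3/M$. Hence
$$\Pr\{Y=y,\ B^c\}\le(3d/M)^{d-1}\le2^{-2\lambda},$$
and Lemma A1 gives one-wayness.

Each $p_i$ has density at most $d$. The probability that some $p_i$ lies within $\eta$ of a multiple of $1/M$ is therefore at most $2\eta(M+1)d^2\le0.01$. Two runs on the same Haar state thus agree with probability at least $0.99-\mathrm{negl}$. By pseudorandomness, two runs on the same random key agree with probability at least $0.98$. For a fixed key the agreement probability is at most $\rho(K)$. Markov's inequality now gives $\rho(K)\ge3/4$ on at least a $0.92$ fraction of keys. ∎

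### A1.2 A random threshold makes the function evaluable

We use the standard device of a randomly placed threshold, as in [30].

**Lemma A3.** A weakly pseudodeterministic one-way function $F$ implies an evaluable function $f$ that no adversary inverts on a uniform input with nonnegligible probability.

*Proof.* Let $\rho(x)\ge3/4$ on a fraction at least $\gamma$ of inputs, where $\gamma$ is an inverse polynomial, and put $m=\lceil\lambda/\gamma\rceil$. Let $\tau$ range over $2^\lambda$ equally spaced points of $[0.6,0.7)$. Define
$$f(x_1,\dots,x_m,\tau)=(z_1,\dots,z_m),\qquad
z_i=\begin{cases}y(x_i)&\text{if }\rho(x_i)\ge\tau,\\ *&\text{otherwise.}\end{cases}$$

To evaluate coordinate $i$, run $F(x_i)$ independently $\lceil2\lambda/\eta^2\rceil$ times. By the Dvoretzky–Kiefer–Wolfowitz inequality, all output frequencies are within $\eta$ of their probabilities, except with probability $2e^{-\lambda}$. Let $\hat\rho$ be the largest frequency. Return the most frequent output if $\hat\rho>\tau+\eta$, return $*$ if $\hat\rho<\tau-\eta$, and abort the evaluation otherwise.

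When the frequencies are accurate, a returned value is correct, and an abort requires $|\rho(x_i)-\tau|\le2\eta$. The abort rate is therefore at most $40m\eta+\mathrm{negl}$. Since $\eta$ may be any inverse polynomial, $f$ is evaluable.

Suppose $A$ inverts $f$ with inverse polynomial probability $\varepsilon$ for infinitely many $\lambda$. Given $y\gets F(x)$, choose a uniform position $i$ and put $y$ there. Sample $\tau$ and the other inputs, and evaluate their coordinates at abort rate $\varepsilon/(6m)$. Run $A$ and return the $i$th input $x_i'$ of its answer.

On a true image, the probability that $A$ inverts and $z_i\ne*$ is at least $(\varepsilon-e^{-\lambda})/m$. On this event the challenge equals $z_i$ with conditional probability at least $0.6$, and a new run of $F(x_i')$ returns $z_i$ with probability at least $0.6$. We therefore invert $F$ with probability at least $0.36\,\varepsilon/m-\varepsilon/(6m)-\mathrm{negl}$, a contradiction. ∎

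### A1.3 The classical construction survives aborts

**Lemma A4.** The function $f$ of Lemma A3 implies an evaluable generator.

*Proof.* Pad $f$ to equal input and output length $\mu\ge\lambda$, reserving a string outside its range to represent $\bot$. Let $g_1=G^f$ be given by Fact 3, and let $c$ be its number of calls. Each call is uniform, so an evaluator for $f$ of abort rate $\delta$ gives one for $g_1$ of abort rate at most $c\delta$.

*Pseudorandomness of $g_1$.* Suppose $D$ accepts $g_1(U_\kappa)$ more often than $U_{\kappa+1}$ by an inverse polynomial $\varepsilon$, for infinitely many $\lambda$. Take $R$ and $Q$ from Fact 3 for the advantage $\varepsilon/4$, and put $\beta=\varepsilon/(4Q)$. Choose an evaluator $E$ for $f$ of abort rate $\delta\le\min\{\varepsilon/(4c),\beta/2\}$.

Define random functions $\hat f$ and $\hat D$ by running $E$ and $D$ once, independently, on every input. The expected signed advantage of $\hat D$ against $G^{\hat f}$ is at least $\varepsilon-c\delta-\mathrm{negl}\ge\varepsilon/2$. It is thus at least $\varepsilon/4$ with probability at least $\varepsilon/4$. Hence $R^{\hat f,\hat D}$ finds an $\hat f$-preimage of $\hat f(u)$, for uniform $u$, with probability at least $\beta$.

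Replacing the challenge $\hat f(u)$ by $f(u)$ loses at most $\delta+\mathrm{negl}$. The queries of $R$ are classical, so both random functions can be sampled as they are queried. We also query $\hat f$ on the final answer $u'$. Except with negligible probability, every sampled value of $\hat f$ other than $\bot$ is correct, and then $\hat f(u')=f(u)$ implies $f(u')=f(u)$. This inverts $f$ with probability at least $\beta/2-\mathrm{negl}$, a contradiction.

*Stretching.* Put $s_0=k$ and $(s_i,b_i)=g_1(s_{i-1})$, and define $g(k)=(b_1,\dots,b_{4\kappa})$. Take an evaluator for $g_1$ of abort rate at most $\delta$ and iterate it, aborting if any call aborts. The result $E'$ is an evaluator for $g$.

One call on a uniform seed can be distinguished from a uniform string with advantage at most $\delta+\mathrm{negl}$. The calls are efficient, so replacing them one at a time, starting with the first, shows that $E'(U_\kappa)$ can be distinguished from $U_{4\kappa}$ with advantage at most $4\kappa\delta+\mathrm{negl}$. Testing for $\bot$ gives the same bound on the abort rate of $E'$. Every adversary therefore has advantage at most $8\kappa\delta+\mathrm{negl}$ against $g(U_\kappa)$. Since $g$ does not depend on $\delta$, it is evaluable and pseudorandom. ∎

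## A2 Pseudorandom phases

This section proves Proposition 2. Fix $\ell\ge1$ and an evaluator for $g$ of abort rate at most $1/(4\ell)$. Let $E$ run it $\lambda$ times and return the first answer other than $\bot$, if there is one. Write $a(k)=\Pr\{E(k)\ne\bot\}$. By Markov's inequality,
$$\Pr_k\{a(k)<1-2^{-\lambda}\}\le\frac1{2\ell}.\tag{A1}$$

### A2.1 Hashing hides what aborts reveal

The phases depend on $a(k)$, which may be correlated with $g(k)$. The next lemma is a computational form of leftover hashing [31]. Let $\tilde a(k)$ be the fraction of $t$ independent runs of $E(k)$ that do not abort.

**Lemma A5.** Let $t$ and $r$ be polynomials. Let $h\in\mathbb F_2^{2\kappa\times4\kappa}$, $k_j\in\{0,1\}^\kappa$, and $u_j\in\{0,1\}^{2\kappa}$ be independent and uniform. Then
$$\bigl(h,\ (\tilde a(k_j),\,hg(k_j))_{j\le r}\bigr)\quad\text{and}\quad\bigl(h,\ (\tilde a(k_j),\,u_j)_{j\le r}\bigr)$$
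are indistinguishable.

*Proof.* A hybrid argument reduces the claim to $r=1$. The values $\tilde a(k_j)$, $g(k_j)$, and $u_j$ at the other positions are independent of $h$ and of the challenged pair, so they can be fixed as advice.

Let $D_v(h,u)$ be the acceptance probability of an adversary on $(h,v,u)$, where $v\in\{0,1/t,\dots,1\}$. Define
$$\Gamma_v(y)=\mathbb E_hD_v(h,hy)-\mathbb E_{h,u}D_v(h,u),\qquad\Gamma(y)=\max_v|\Gamma_v(y)|.$$
Since $h$ is independent of $(g(k),\tilde a(k))$, the advantage is at most $\mathbb E\,\Gamma(g(U_\kappa))$.

Put $e_y(h,u)=2^{2\kappa}\mathbf 1\{hy=u\}-1$. Under the uniform measure on $(h,u)$,
$$\langle e_y,e_{y'}\rangle=2^{2\kappa}\Pr\{hy=hy'\}-1.$$
These functions are thus orthogonal and have squared norm below $2^{2\kappa}$. Since $\Gamma_v(y)=\langle e_y,D_v\rangle$, Bessel's inequality gives $\sum_y\Gamma_v(y)^2\le2^{2\kappa}$. Hence $\mathbb E\,\Gamma(U_{4\kappa})\le(t+1)2^{-\kappa}$.

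Given $y$, sampling estimates $\Gamma(y)$ within any inverse polynomial $\gamma$, except with negligible probability. Consider the test that accepts with probability equal to this estimate. Pseudorandomness of $g$ gives $\mathbb E\,\Gamma(g(U_\kappa))\le2\gamma+\mathrm{negl}$. This holds for every inverse polynomial $\gamma$, so the advantage is negligible. ∎

### A2.2 One tree

Label each binary string $w$ of length at most $\ell$ by a seed $k_w\in\{0,1\}^\kappa$. For a leaf $x$, define
$$p(x)=\frac{k_x}{2^\kappa}\prod_{w\prec x}a(k_w),\tag{A2}$$
where $w$ ranges over the $\ell$ proper prefixes of $x$.

In a *real tree*, the root and $h$ are uniform and $(k_{w0},k_{w1})=hg(k_w)$. For every key and every $x$, the test of Algorithm 1 accepts with probability negligibly close to (A2), because each of its $\ell$ evaluations is wrong with negligible probability. In an *ideal tree*, all labels are independent and uniform. Facts 1 and 2 simulate queries to $\Delta[p]$ efficiently for both kinds of tree.

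The proof of the next lemma follows Zhandry's analysis [25] of the tree construction of [21].

**Lemma A6.** The unitaries $\Delta[p]$ of a real tree and of an ideal tree are indistinguishable.

*Proof.* In hybrid $i$, the labels at depth at most $i$ are independent and uniform, and deeper labels are derived with $h$ and $g$. Hybrid $0$ is real and hybrid $\ell$ is ideal. If the lemma fails, then for infinitely many $\lambda$ a $q$-query adversary separates some hybrids $i$ and $i+1$ by an inverse polynomial $\varepsilon$.

In both hybrids, replace the factor $a(k_w)$ at each node of depth $i$ by an independent estimate $\tilde a_w$ from $t=\lceil(\ell+\lambda)/\eta^2\rceil$ runs, where $\eta=\varepsilon/(100q)$. By Hoeffding's inequality and a union bound, all estimates are within $\eta$ except with negligible probability. Each query then changes by at most $2\pi\eta$ in operator norm, so a gap of at least $3\varepsilon/4$ remains.

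Consider the table $w\mapsto(\tilde a_w,k_{w0},k_{w1})$ on nodes of depth $i$. Given $h$, its entries are independent of each other and of the labels at depth less than $i$. Each entry has the law of $(\tilde a(k),hg(k))$ in hybrid $i$ and of $(\tilde a(k),U_{2\kappa})$ in hybrid $i+1$.

In both hybrids, one efficient circuit accepts $x$ with the modified probability (A2), up to negligible error. It runs $E$ on the labels of the prefixes of length less than $i$ and rejects on an abort. It then reads the table, continues with probability $\tilde a_w$, and follows Algorithm 1 from the appropriate child of $w$. By Fact 1, the whole experiment can be simulated with a polynomial number $q'$ of queries to the table and to the upper labels.

Apply part 2 of Fact 2 conditionally on $h$, with a sufficiently large power of two $r=O(q'^3/\varepsilon)$. The table is now filled from $r$ samples, and a gap of at least $\varepsilon/2$ remains. By part 1, the choice of a sample for each entry and the upper labels can be generated with limited independence. The experiment is then an efficient test of $h$ and $r$ samples, which contradicts Lemma A5. ∎

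### A2.3 One reliable path per input suffices

**Lemma A7.** Let $p_1,\dots,p_\lambda$ come from independent ideal trees, and put $\theta=\sum_jp_j$. Any $q$-query algorithm distinguishes $\Delta[\theta]$ from a diagonal unitary with ideal phases with advantage at most
$$q\bigl(2\pi(\ell+1)2^{-\lambda}+2\cdot2^{-\lambda/2}\bigr).$$

*Proof.* Call a tree reliable at $x$ if $a(k_w)\ge1-2^{-\lambda}$ for all $w\prec x$. By (A1), this has probability at least $1/2$. Let $Z$ be the set of inputs at which no tree is reliable. It depends only on the internal labels, and $\Pr\{x\in Z\}\le2^{-\lambda}$ for every $x$.

Take independent uniform $\xi_x\in[0,1)$. For $x\in Z$, put $\theta^*(x)=\xi_x$. Otherwise let $j$ be the first tree that is reliable at $x$, with leaf label $k_{j,x}$, and put
$$\theta^*(x)=\frac{k_{j,x}+\xi_x}{2^\kappa}+\sum_{j'\ne j}p_{j'}(x).$$
Given all internal labels, the values $\theta^*(x)$ are independent and uniform modulo one. Thus $\Delta[\theta^*]$ has ideal phases and is independent of $Z$. Outside $Z$ we have $|\theta-\theta^*|\le(\ell+1)2^{-\lambda}$.

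Let $\phi_s$ be the purified state before query $s$ in the run with $\theta^*$, and let $\Pi_Z$ project the query register onto $Z$. The hybrid bound of [32] shows that the two final states differ in norm by at most
$$\sum_{s\le q}\bigl(2\pi(\ell+1)2^{-\lambda}+2\|\Pi_Z\phi_s\|\bigr).$$
Since $\phi_s$ is independent of $Z$, we have $\mathbb E\|\Pi_Z\phi_s\|^2\le2^{-\lambda}$. Taking expectations proves the claim. ∎

*Proof of Proposition 2.* By Fact 1, Algorithm 1 implements $\Delta[\sum_jp_j]$ for real trees with negligible error, and likewise its controlled version and inverse. Lemma A6 replaces the trees by ideal ones, one at a time, with the other trees simulated. Lemma A7 then gives pseudorandomness.

The key has $\lambda(8\kappa^2+\kappa)\le\lambda^C$ bits, for a constant $C$ that does not depend on $\ell$. To obtain a $\lambda$-bit key, run the construction at parameter $\lambda'=\lfloor\lambda^{1/C}\rfloor$ and ignore unused key bits. Choose a depth polynomial in $\lambda'$ that is at least $\ell(\lambda)$, and pad inputs with zeros. The parameters $\lambda$ and $\lambda'$ are polynomially related, so efficiency and security are preserved. ∎

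## A3 States and unitaries from random phases

This section proves Proposition 3. Each object below is a function of $\theta$ that can be implemented with polynomially many queries and negligible error, for every $\theta$. It therefore suffices to prove security for ideal $\theta$. Different components use disjoint parts of the domain and are then independent. We write $\Lambda$ for a diagonal $n$-qubit unitary obtained from one such part.

### A3.1 Coins

A Hadamard test on a phase $\vartheta=\theta(z)$ returns $1$ with probability $(1+\cos2\pi\vartheta)/2$. An *$\eta$-coin* is the majority of an odd number, at least $4\lambda/\eta^2$, of these tests.

Call $\vartheta$ decisive if $|\cos2\pi\vartheta|\ge\eta$. For a decisive phase, the coin equals $\sigma(\vartheta)=\mathbf 1\{\cos2\pi\vartheta>0\}$ except with probability $e^{-2\lambda}$. A uniform phase is decisive with probability at least $1-\eta$. The shift $\vartheta\mapsto\vartheta+1/2$ shows that its coin is unbiased, and that $\sigma(\vartheta)$ is unbiased given that $\vartheta$ is decisive.

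**Lemma A8.** For $\eta=\varepsilon^2/(4L)$, the $\eta$-coins of $L$ distinct phases of $\theta_K$ form an $\varepsilon$-pseudodeterministic generator with $L$ output bits.

*Proof.* For ideal $\theta$ the output is uniform, and two runs disagree with probability at most $L\eta+2Le^{-2\lambda}\le\varepsilon^2/2$. For a random key the output is therefore pseudorandom, and two runs disagree with probability at most $\varepsilon^2$. For a fixed key the disagreement probability is at least $1-\rho(K)$. Markov's inequality completes the proof. ∎

### A3.2 Designs

**Lemma A9.** There is an $n$-qubit unitary $V[\theta]$ that uses polynomially many phases and has two properties.

1. For every $\theta$, it is a product of polynomially many symmetric unitaries, each implementable with negligible error.
2. For ideal $\theta$, it can be coupled to a draw $\widetilde V$ from an exact 3-design so that $\mathbb E\|V[\theta]-\widetilde V\|$ is negligible.

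*Proof.* The gates $S$, $HSH$, and $CZ$ generate the Clifford group modulo phases. Let the sampler of Fact 4 use $m$ random bits. By repeating a list of all these gates, we can write its output on the string $y$ as
$$C(y)=G_N^{b_N(y)}\cdots G_1^{b_1(y)},$$
with fixed gates $G_i$ and efficiently computable bits $b_i(y)$. Each gate has the form $G_i=\exp(2\pi\mathrm i\,c_i\Pi_i)$, where $c_i\in\{1/4,1/2\}$ and $\Pi_i$ is one of the real projectors $|1\rangle\langle1|$, $|-\rangle\langle-|$, and $|11\rangle\langle11|$.

Take $m$ phases, and let $Y$ be the string of their $\eta$-coins with $\eta=1/(2m)$. Given these phases, put $\beta_i=\Pr\{b_i(Y)=1\}$. A *block* is the product of the gates $\exp(2\pi\mathrm i\,c_i\beta_i\Pi_i)$ in the same order. Each is symmetric, and each is implemented by Fact 1, with Hadamard gates where needed. Let $V[\theta]$ be the product of $\lambda$ blocks on disjoint sets of phases.

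Call a block good if all its phases are decisive. This has probability at least $1/2$. Given that a block is good, its string $\sigma$ of signs is uniform, and the block is within $\pi Nm\,e^{-2\lambda}$ of $C(\sigma)$.

Some block is good except with probability $2^{-\lambda}$. Condition on the set of good blocks and on the phases of all blocks except the first good one. Then $V[\theta]$ is negligibly close to $AC(\sigma)A'$ for fixed unitaries $A$ and $A'$. We obtain $\widetilde V$ by coupling $C(\sigma)$ to an exactly uniform Clifford element. If no block is good, let $\widetilde V$ be a uniform Clifford element. The law of $\widetilde V$ is a mixture of translates of an exact 3-design. ∎

### A3.3 States of every length

We alternate designs with random phases and analyze the walk by a contracting coupling. Couplings of this kind were used for Kac's walk in [33].

**Lemma A10 (Contraction).** Let $\psi,\phi\in\mathbb C^d$ be unit vectors with $s=\langle\psi,\phi\rangle\in[0,1]$. Let $V$ be drawn from an exact 3-design, and put $u=V\psi$ and $v=V\phi$. Then
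$$\mathbb E\sum_z(|u_z|-|v_z|)^2\le\frac{95}{96}\|\psi-\phi\|^2.$$

*Proof.* Put $\beta=\|\psi-\phi\|^2=2(1-s)$, which we may assume is positive, and put $w_z=\bar u_zv_z$. With the convention $0/0=0$,
$$\beta-\sum_z(|u_z|-|v_z|)^2=2\sum_z(|w_z|-\operatorname{Re}w_z)\ge\sum_z\frac{(\operatorname{Im}w_z)^2}{|w_z|}.\tag{A3}$$

For $t\le3$, the $t$th moment operator of a row of $V$ is the sum of the $t!$ tensor permutations divided by $d(d+1)\cdots(d+t-1)$. Thus $\mathbb E|w_z|^2=(1+s^2)/\{d(d+1)\}$ and $\mathbb Ew_z^2=2s^2/\{d(d+1)\}$, so
$$\mathbb E(\operatorname{Im}w_z)^2=\frac{1-s^2}{2d(d+1)}\ge\frac{\beta}{4d(d+1)}.$$
We also have $|\operatorname{Im}w_z|\le|u_z||v_z-u_z|$ and $|w_z|\le(|u_z|^2+|v_z|^2)/2$. The third moment gives
$$\mathbb E\bigl[(\operatorname{Im}w_z)^2|w_z|\bigr]\le\frac{6\beta}{d(d+1)(d+2)}.$$
By the Cauchy–Schwarz inequality,
$$\mathbb E\frac{(\operatorname{Im}w_z)^2}{|w_z|}\ge\frac{\{\mathbb E(\operatorname{Im}w_z)^2\}^2}{\mathbb E[(\operatorname{Im}w_z)^2|w_z|]}\ge\frac{\beta}{96d}.$$
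Summing over $z$ in (A3) proves the claim. ∎

**Lemma A11.** Let $n\ge1$, $\ell\ge0$, and $T=1+96(\ell+2\lambda)$. With independent unitaries $V_j$ from Lemma A9, define
$$\psi_x=\Lambda_{T,x}V_T\cdots\Lambda_{1,x}V_1|0^n\rangle,\qquad x\in\{0,1\}^\ell.$$
For ideal $\theta$, these vectors can be coupled to independent Haar unit vectors $\phi_x$ so that $\mathbb E\max_x\|\psi_x-\phi_x\|$ is negligible.

*Proof.* Replacing each $V_j$ by $\widetilde V_j$ has negligible cost, simultaneously for all $x$. Let $\psi_x^{(j)}$ be the vector after $j$ steps, and let $\phi_x^{(0)}$ be independent Haar vectors.

At step $j$, choose a diagonal unitary $Z_{j,x}$ that gives each coordinate of $\widetilde V_j\phi_x^{(j-1)}$ the argument of the same coordinate of $\widetilde V_j\psi_x^{(j-1)}$. Put
$$\phi_x^{(j)}=\Lambda_{j,x}Z_{j,x}\widetilde V_j\phi_x^{(j-1)}.$$
Given the past and $\widetilde V_j$, the matrices $\Lambda_{j,x}Z_{j,x}$ are independent uniform diagonal unitaries. Together with $\widetilde V_j$, they are therefore independent of the vectors $\phi_x^{(j-1)}$. It follows that the $\phi_x^{(j)}$ are again independent Haar vectors.

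After each step the coordinates of $\psi_x^{(j)}$ and $\phi_x^{(j)}$ have equal arguments, so their inner product lies in $[0,1]$. Their squared distance is at most $2$ after the first step. By Lemma A10, each later step multiplies its expectation by at most $95/96$. Hence
$$\mathbb E\sum_x\|\psi_x^{(T)}-\phi_x^{(T)}\|^2\le2^{\ell+1}e^{-\ell-2\lambda}.\qquad∎$$

One query applies $\Lambda_{j,x}$ for all $x$ in superposition, so $|x\rangle\mapsto|x\rangle|\psi_x\rangle$ is efficient. Its operator distance from $|x\rangle\mapsto|x\rangle|\phi_x\rangle$ is $\max_x\|\psi_x-\phi_x\|$. This gives function-like states of all lengths, and $\ell=0$ gives PRS.

### A3.4 Unitaries

The permutations $S_L$ and $S_R$ of Fact 5 require reliable classical function values, which we do not have. The next proof introduces them only in the analysis.

Let $H_L$ and $H_R$ be the Hadamard transforms on the two halves of the register. Put
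$$X_L=H_L\Lambda'H_L,\qquad X_R=H_R\Lambda''H_R,\qquad B=\Lambda X_LVX_R,$$
where $\Lambda,\Lambda',\Lambda''$ and the unitary $V$ of Lemma A9 use disjoint phases.

**Lemma A12.** Let $n=\omega(\log\lambda)$ be even, and let $B_1,B_2$ be two copies of $B$ on disjoint phases of a pseudorandom diagonal unitary. Then $B_2B_1$ is a strong PRU.

*Proof.* The unitary $B_2B_1$ is a product of implementable symmetric unitaries. Reversing their order gives its transpose, inverting each gives its conjugate, and doing both gives its inverse. All four kinds of query can thus be simulated with queries to $\theta$, and we may take $\theta$ to be ideal.

Replace both copies of $V$ by $\widetilde V$ at negligible cost. Then $B_1$ and $B_2$ are independent draws from one exact 2-design.

Draw $S_R,S_L,\Phi$ independently as in Fact 5, and condition on them. In $B_2S_RS_L\Phi B_1$, the factors between the two copies of $\widetilde V$ are
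$$X_RS_RS_L\Phi\Lambda X_L=(X_RS_R)\,(S_L\Phi\Lambda S_L^\dagger)\,(S_LX_L).$$
The matrices $H_RS_RH_R$ and $H_LS_LH_L$ are diagonal. The law of a uniform diagonal unitary is invariant under multiplication by a fixed diagonal unitary and under conjugation by a permutation. The three factors on the right are therefore independent and have the laws of $X_R$, $\Lambda$, and $X_L$.

Hence $B_2B_1$ has the same law as $B_2S_RS_L\Phi B_1$. By Fact 5, it is indistinguishable from a Haar unitary. ∎

Lemmas A8, A11, and A12 prove Proposition 3, and Theorem 1 follows from Propositions 1 to 3. The short PRS enters only through the circuit of Lemma A2. Fact 1 runs a dilation of that circuit forward and backward, which gives the last sentence of the theorem.

## A4 Proofs of the two consequences

*Proof of Theorem 2.* Proposition 1 gives (a)⇒(b), and Propositions 1 and 2 give (b)⇒(c). Proposition 3 gives (c)⇒(d) and (c)⇒(e). Taking $\ell=0$ and $n=\lceil\log_2\lambda\rceil$ gives (e)⇒(a). For (d)⇒(b), take $\varepsilon=1/4$ and output length $2\lambda$, and apply Lemma A1 with $Y=U_{2\lambda}$. ∎

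*Proof of Corollary 1.* The primitive of [15] assigns a tensor product of single-qubit unitaries to each input $x\in\{0,1\}^\ell$, where $\ell=\omega(\log\lambda)$. Under forward and inverse queries in superposition over $x$, its factors are indistinguishable from independent Haar elements of $\mathrm U(2)$.

As observed in [15], applying a single-qubit unitary to both halves of a singlet multiplies the singlet by the determinant. With one singlet per factor, two queries thus implement $\Delta[\theta]$ or its inverse, where $e^{2\pi i\theta(x)}$ is the product of the determinants. For Haar factors, $\theta$ is ideal.

To add a control, reserve one input $x_0$ and query it when the control bit is zero. Up to a global phase, this gives the controlled unitary with phases $\theta(x)-\theta(x_0)$, which are again ideal for $x\ne x_0$. Lemma A12 uses only $6\cdot2^n+\mathrm{poly}(\lambda)$ phases, and its proof does not depend on the distribution of the key. It therefore applies with $n=2\lfloor\ell/4\rfloor$. ∎
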